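\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The bounds in the theorems of Higman and Kreknin]{On the bounds in the theorems of Higman and Kreknin about fixed-point-free automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is proved that a finite group or a Lie ring with a fixed-point-free automorphism of prime order $p$ has derived length at most $f(p)$ and nilpotency class less than $2^{f(p)}$, where $f(p)=p^{(1+o(1))\log_2p}$ is quasipolynomial. The bounds known since the work of Kreknin and Kostrikin in 1963 were exponential and doubly exponential in $p$, respectively. For a Lie ring with a fixed-point-free automorphism of arbitrary finite order $n$, Kreknin's bound $2^n-2$ for the derived length is replaced by $2^{O(\sqrt{n\log n})}$.
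\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group with an automorphism $\varphi$ whose fixed-point subgroup $C_G(\varphi)$ is small. A long line of results shows that $G$ is then close to being nilpotent. It begins with Thompson's theorem \cite{tho59}, by which $G$ is nilpotent if $\varphi$ has prime order and is fixed-point-free, that is, $C_G(\varphi)=1$. For an arbitrary automorphism, Khukhro \cite{khu25} recently found a soluble subgroup with index and Fitting height bounded in terms of $|\varphi|$ and $|C_G(\varphi)|$. As pointed out in \cite[Remark~1.4]{khu25}, such theorems lead to the problem of bounding the derived length and the class of nilpotent groups.

The work on this problem rests on three classical theorems about Lie rings. Higman \cite{hi} proved that a Lie ring with a fixed-point-free automorphism of prime order $p$ is nilpotent of class bounded in terms of $p$. The least such bound $h(p)$ is called Higman's function, and it also bounds the class of the group in Thompson's theorem. Kreknin \cite{kr} proved that a Lie ring with a fixed-point-free automorphism of any finite order $n$ is soluble of derived length at most $2^n-2$; for a $(\Z/n\Z)$-graded Lie ring with trivial zero component his bound is $2^{n-1}-1$. Kreknin and Kostrikin \cite{kr-ko} estimated the class in terms of $p$ and the derived length, which gives, for odd $p$,
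\begin{equation}\label{e-kk}
h(p)\leqslant \frac{(p-1)^{2^{p-1}-1}-1}{p-2}.
\end{equation}
These theorems are also the basic tools for automorphisms with few fixed points; see \cite{khu90,khu98}.

To our knowledge, the order of magnitude of Kreknin's bound has not been improved since 1963, even for prime $n$. The passage from the derived length to the class was sharpened, for example by Shumyatsky \cite{shu05}, but this leaves the bound for $h(p)$ doubly exponential. Shalev \cite{sha93} showed that the order of the automorphism in Kreknin's argument can be replaced by the number $d$ of non-zero homogeneous components. The corresponding bound for the class has the form $d^{2^d}$; see Moens \cite{moe} and the recent paper of Burde and Moens \cite{bu-mo}.

Our main theorem replaces the exponential function of $p$ by a quasipolynomial one. All logarithms are to base $2$. For an integer $d\geqslant 2$ we put
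$$
f(d)=2d\,\big(d\lceil\log d\rceil\big)^{\lfloor\log d\rfloor}=d^{(1+o(1))\log d}.
$$

\begin{theorem}\label{t-p}
If a finite group or a Lie ring admits a fixed-point-free automorphism of prime order $p$, then its derived length is at most $f(p)$ and its nilpotency class is less than $2^{f(p)}$. In particular, $h(p)<2^{f(p)}$.
\end{theorem}

An element of prime order in a Frobenius complement acts fixed-point-freely on the kernel, so the following is immediate.

\begin{corollary}\label{c-frob}
If the complement of a finite Frobenius group has order divisible by a prime $p$, then the kernel has derived length at most $f(p)$ and class less than $2^{f(p)}$.
\end{corollary}

We derive Theorem~\ref{t-p} from a result on graded Lie rings in which only the number of non-zero components matters. Following Moens \cite{moe}, we call a finite subset $X$ of an abelian group \emph{arithmetically free} if there are no $x,a\in X$ such that $x+ja\in X$ for all integers $j\geqslant 0$. Such a set does not contain $0$. Every finite set of non-zero elements of $\Z/p\Z$, or of a torsion-free abelian group, is arithmetically free.

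\begin{theorem}\label{t-gr}
Let $\Gamma$ be an abelian group all of whose finite subgroups are cyclic, and let $X$ be an arithmetically free subset of $\Gamma$ with $|X|\leqslant d$, where $d\geqslant2$. Then every $\Gamma$-graded Lie ring $L=\bigoplus_{a\in X}L_a$ is nilpotent of class less than $2^{f(d)}$, and hence has derived length at most $f(d)$.
\end{theorem}

Here $\Gamma$ may be the multiplicative group of any field, so the theorem improves the bound $d^{2^d}$ mentioned above.

Let us describe the proof. Kreknin shows that a term of the derived series lies in the subring generated by some of the components. He discards the components one by one, and each step \emph{doubles} the index of the term. We consider all sets of components of a given size at once. Then discarding a component only \emph{adds} to the index the logarithm of the nilpotency index of a subring $P$ acting on $L/P$ (Lemma~\ref{l-key}). Estimating that index looks like the original problem. But if the grading group is placed on a circle and $P$ contains all components within distance $\delta$ of $0$, then $L/P$ has no components on an arc of length $2\delta$. This permits a recursion in which the length of the arc doubles, and which therefore has depth only $\log d$.

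For an automorphism of composite order the ring need not be nilpotent, and this recursion is not available. The same lemma still gives a subexponential bound.

\begin{theorem}\label{t-n}
If a Lie ring $L$ admits a fixed-point-free automorphism of finite order $n$, then its derived length is less than $2^b\,n\,(b+1)^{n/b}$ for every integer $b$ with $1\leqslant b\leqslant n$. In particular, the derived length is at most
$$
2^{(1+o(1))\sqrt{2n\log n}}.
$$
\end{theorem}

A variant of the classical algebra of triangular derivations shows how much room is left for improvement.

\begin{proposition}\label{p-low}
If $k\geqslant1$ and $k(k+1)/2<n$, then there are a finite nilpotent Lie ring and a finite nilpotent group of derived length at least $k$ that admit fixed-point-free automorphisms of order $n$.
\end{proposition}

Thus the function $f(p)$ in Theorem~\ref{t-p} cannot be replaced by one that grows more slowly than $\sqrt p$, and
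$$
\big(\tfrac12-o(1)\big)\log p\;\leqslant\;\log\log h(p)\;\leqslant\;\big(1+o(1)\big)(\log p)^2 .
$$
For comparison, \eqref{e-kk} gives $\log\log h(p)\leqslant(1+o(1))\,p$.

\begin{remark}\label{r-1}
The new bounds carry over to finite $p$-groups with a small centralizer. Suppose that a finite $p$-group admits an automorphism of order $p^k$ with $m$ fixed points. It is known that the group has a subgroup of index bounded in terms of $m$ and $p^k$ whose derived length is at most the best bound in Kreknin's theorem for $n=p^k$, and that for $k=1$ there is such a subgroup of class at most $h(p)$; see Jaikin-Zapirain and Khukhro \cite{ja-kh}. Theorems~\ref{t-n} and~\ref{t-p} bound these two quantities.
\end{remark}

\section{Preliminaries}

In this section we fix the notation and prove several lemmas on graded modules. We also recall how a fixed-point-free automorphism gives rise to a grading.

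The derived series of a Lie ring $L$ is $L=L^{(0)}\supseteq L^{(1)}\supseteq\cdots$, and its lower central series is $L=\gamma_1(L)\supseteq\gamma_2(L)\supseteq\cdots$. We often use the inclusion $L^{(t)}\subseteq\gamma_{2^t}(L)$, which holds for groups as well. Long commutators are left-normed.

Modules are right modules, so that $v[y,z]=vyz-vzy$. If $U$ is a subset of an $L$-module and $Y\subseteq L$, then $UY$ is the additive subgroup generated by the elements $uy$ with $u\in U$, $y\in Y$. We put $UY^0=U$ and $UY^{r+1}=(UY^r)Y$. If $U$ is a submodule and $Y$ is an ideal, then $UY$ is a submodule. The ring $L$ is a module over itself by $vy=[v,y]$, and then $LL^r=\gamma_{r+1}(L)$.

Let $\Gamma$ be an additive abelian group. A Lie ring $L=\bigoplus_{a\in\Gamma}L_a$ is $\Gamma$-graded if $[L_a,L_b]\subseteq L_{a+b}$, and an $L$-module $V=\bigoplus_{x\in\Gamma}V_x$ is graded if $V_xL_a\subseteq V_{x+a}$. The support of $V$ is $\supp V=\{x\in\Gamma\mid V_x\ne0\}$. A subring or an ideal $M$ is homogeneous if it is the sum of its components $M_a=M\cap L_a$.

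\begin{notation}
For $A\subseteq\Gamma$, let $L\gen{A}$ denote the subring generated by all the $L_a$ with $a\in A$.
\end{notation}

The subring $P=L\gen A$ is homogeneous, and $L/P$ is a graded $P$-module whose support is contained in $(\supp L)\setminus A$.

\begin{lemma}\label{l-gen}
If a Lie ring $K$ is generated by a subset $Y$, then $VK=VY$ for every $K$-module $V$.
\end{lemma}

\begin{proof}
The elements $z\in K$ such that $Vz\subseteq VY$ form a subring, because $v[z,z']=(vz)z'-(vz')z$. This subring contains $Y$.
\end{proof}

The next lemma is the argument of Kreknin and Kostrikin \cite{kr-ko}, as extended to arithmetically free sets in \cite{moe}. We need it for modules.

\begin{lemma}\label{l-kk}
Let $V$ be a graded module over a graded Lie ring $L$. Suppose that both supports lie in an arithmetically free set $X$ with $|X|\leqslant d$. Then
$$
VL^{rd^t}\subseteq V\big(L^{(t)}\big)^r\qquad\text{for all } r,t\geqslant0 .
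$$
\end{lemma}

\begin{proof}
We first show that $VL^d\subseteq VL^{(1)}$. After factoring out $VL^{(1)}$ we can assume that the elements of $L$ act as commuting operators. Suppose that $vy_1\cdots y_d\ne0$ for some $v\in V_x$ and $y_i\in L_{a_i}$. Then $x,a_1,\dots,a_d\in X$, and the product stays non-zero when any of the $y_i$ are omitted. Hence all the sets
$$
\Sigma_0=\{x\},\qquad \Sigma_i=\Sigma_{i-1}\cup(\Sigma_{i-1}+a_i)\quad(1\leqslant i\leqslant d)
$$
lie in $X$. Since $|X|\leqslant d$, we have $\Sigma_i=\Sigma_{i-1}$ for some $i$. Then $x+ja_i\in X$ for all $j\geqslant0$, a contradiction.

Applying this inclusion to the submodules $V(L^{(1)})^j$ in turn, we get $VL^{rd}\subseteq V(L^{(1)})^r$ for all $r$. The lemma follows by induction on $t$, since $V$ and $L^{(1)}$ satisfy the same hypotheses.
\end{proof}

For gradings by real numbers, nilpotency follows from a highest weight argument. It resembles the familiar estimate for the Loewy length of a quasi-hereditary algebra, and we claim no novelty for it.

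\begin{lemma}\label{l-real}
Let $K$ be an $\R$-graded Lie ring with $K_0=0$, and let $V$ be a graded $K$-module with $|\supp V|\leqslant d$. Then $VK^{2^d-1}=0$.
\end{lemma}

\begin{proof}
We use induction on $d$; there is nothing to prove if $V=0$. Let $x$ be the largest element of $\supp V$, and put
$$
N=\bigoplus_{a<0}K_a,\qquad U=\sum_{j\geqslant1}V_xN^j .
$$
We claim that $(V_xN^j)K\subseteq U$ for all $j\geqslant 0$. For $j=0$ this holds because $V_xK_a=0$ for $a\geqslant0$. If $j\geqslant 1$, $w\in V_xN^{j-1}$, $y\in N$, and $z\in K$, then by induction on $j$
$$
wyz=wzy+w[y,z]\in UN+U=U .
$$
Thus $(V_x+U)K\subseteq U$. The graded modules $U$ and $V/(V_x+U)$ have no component of degree $x$, so their supports have at most $d-1$ elements. For $c=2^{d-1}-1$ we obtain successively $VK^c\subseteq V_x+U$, $VK^{c+1}\subseteq U$, and $VK^{2c+1}=0$.
\end{proof}

We now consider gradings by the circle $\T=\R/\Z$. A real subscript in $L_a$ or $V_x$ is read modulo $1$. We say that a $\T$-graded module $V$ has a \emph{gap of length} $\delta>0$ if there is $u\in\R$ such that
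\begin{equation}\label{e-gap}
V_x=0\qquad\text{whenever}\quad u-\delta<x<u .
\end{equation}
Let $I_\delta$ denote the image in $\T$ of the open interval $(-\delta,\delta)$. A gap allows us to cut the circle, by means of the usual loop construction, and to apply Lemma~\ref{l-real}.

\begin{lemma}\label{l-gap}
Let $L$ be a $\T$-graded Lie ring with $L_0=0$. Let $V$ be a graded $L$-module with $|\supp V|\leqslant d$ that satisfies \eqref{e-gap}, and put $r=2^d-1$.
\begin{itemize}
\item[\rm (a)] If $x_0,\dots,x_r$ are real numbers in $[u,u+1)$ such that $x_j-x_{j-1}>-\delta$ for $1\leqslant j\leqslant r$, then
$V_{x_0}L_{x_1-x_0}\cdots L_{x_r-x_{r-1}}=0$.
\item[\rm (b)] If $Q=L\gen{I_\delta}$, then $VQ^r=0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Form the $\R$-graded Lie ring and module
$$
\widehat L=\bigoplus_{a\in\R}L_at^a,\qquad \widehat V=\bigoplus_{x\in\R}V_xt^x ,
$$
with $[yt^a,zt^b]=[y,z]t^{a+b}$ and $(vt^x)(yt^a)=(vy)t^{x+a}$. Let $K$ be the subring of $\widehat L$ generated by the components of degree greater than $-\delta$. Then $K_0=0$.

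If $x\geqslant u$ and $a>-\delta$, then either $x+a\geqslant u$ or $V_{x+a}=0$. Hence $W=\bigoplus_{x\geqslant u}V_xt^x$ is invariant under the generators of $K$, and so is a $K$-submodule. By periodicity, so is $W'=\bigoplus_{x\geqslant u+1}V_xt^x$. The components of $W/W'$ are the $V_xt^x$ with $u\leqslant x<u+1$, and at most $d$ of them are non-zero. By Lemma~\ref{l-real} we have $WK^r\subseteq W'$. In particular,
$$
\big(V_{x_0}L_{x_1-x_0}\cdots L_{x_r-x_{r-1}}\big)t^{x_r}\subseteq W' .
$$
Since $x_r<u+1$, the left-hand side is zero.

(b) By repeated application of Lemma~\ref{l-gen}, the subgroup $VQ^r$ is the sum of the products $V_{x_0}L_{a_1}\cdots L_{a_r}$ with $x_0\in[u,u+1)$ and $|a_j|<\delta$. Suppose that one of them is non-zero, and put $x_j=x_0+a_1+\dots+a_j$. Then $V_{x_j}\ne0$, so no $x_j$ lies in $(u-\delta,u)$ or in $(u+1-\delta,u+1)$. A step of length less than $\delta$ cannot cross either of these intervals. Hence all the $x_j$ lie in $[u,u+1-\delta]$, which contradicts part (a).
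\end{proof}

The last lemma is the standard reduction from \cite{hi,kr}.

\begin{lemma}\label{l-aut}
Let $\varphi$ be a fixed-point-free automorphism of a Lie ring $L$ with $\varphi^n=1$, and let $T$ be the ideal of the elements annihilated by some power of $n$. Then each of $L/T$ and $T$ embeds in a $(\Z/n\Z)$-graded Lie ring with trivial zero component. If $n$ is a prime, then $T=0$.
\end{lemma}

\begin{proof}
Let $R=\Z[1/n,\omega]$, where $\omega$ is a primitive complex $n$th root of unity. This is a free $\Z[1/n]$-module with a basis containing $1$. Therefore the map $L\to L\otimes_\Z R$ has kernel $T$, and $\varphi-1$ remains injective on $L\otimes_\Z R$. The idempotents $\frac1n\sum_{j=0}^{n-1}\omega^{-ij}\varphi^j$ decompose $L\otimes_\Z R$ into the direct sum of the subgroups $\{x\mid x^\varphi=\omega^ix\}$, $i\in\Z/n\Z$. This is a grading with trivial zero component, which proves the assertion about $L/T$.

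The ring $T$ is the direct sum of its $q$-primary ideals $T_q$ over the primes $q$ dividing $n$. Write $n=q^an'$ with $q\nmid n'$, and put $\psi=\varphi^{q^a}$. If $\psi$ fixed some $0\ne x\in T_q$, then the $\gen\varphi$-orbit of $x$ would span a non-zero finite $q$-group on which $\varphi$ acts with $q$-power order, and $\varphi$ would have a non-zero fixed point. So $\psi$ is fixed-point-free on $T_q$. In particular, $T_q=0$ if $n'=1$. By the first paragraph applied to $T_q$, $\psi$, and $n'$, the ring $T_q$ embeds in a Lie ring graded by the subgroup of order $n'$ of $\Z/n\Z$, with trivial zero component. It remains to take the direct sum over $q$.
\end{proof}

\section{Proofs of the main results}

Both upper bounds depend on the following lemma. It says that if an ideal falls into the subring $P=L\gen A$ as soon as \emph{any one} further component is adjoined to $P$, then the lower central series of the ideal is controlled by the action of $P$ on $L/P$.

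\begin{lemma}\label{l-key}
Let $L$ be a $\Gamma$-graded Lie ring with $L_0=0$. Let $A\subseteq\Gamma$, and put $P=L\gen A$ and $Y=(\supp L)\setminus A$. Let $J$ be a homogeneous ideal of $L$, and suppose that for every $s\in Y$ we are given a subset $A(s)\subseteq A$ such that
$$
J\subseteq L\gen{A(s)\cup\{s\}} .
$$
Call a sequence $s_0,\dots,s_r$ of elements of $Y$ admissible if $s_j-s_{j-1}\in A(s_j)$ for $1\leqslant j\leqslant r$. Then for every $r\geqslant0$
\begin{equation}\label{e-key}
\gamma_{r+1}(J)\subseteq P+\sum\,[L_{s_0},L_{s_1-s_0},\dots,L_{s_r-s_{r-1}}],
\end{equation}
where the sum is over all admissible sequences $s_0,\dots,s_r$. In particular, $\gamma_{r+1}(J)\subseteq P+LP^r$.
\end{lemma}

\begin{proof}
Every component of $L$ whose degree is outside $Y$ lies in $P$. For $s\in Y$, let $C_r(s)$ be the part of the sum in \eqref{e-key} taken over the sequences with $s_r=s$. It suffices to prove that
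$$
\gamma_{r+1}(J)_s\subseteq P+C_r(s)\qquad\text{for all }s\in Y .
$$
For $r=0$ this is clear, since $C_0(s)=L_s$.

Let $r\geqslant1$ and $M=\gamma_r(J)$. As an ideal of $L$, the subring $M$ is a module over $L\gen{A(s)\cup\{s\}}$. By Lemma~\ref{l-gen},
$$
[M,J]\subseteq\big[M,\,L\gen{A(s)\cup\{s\}}\big]=[M,L_s]+\sum_{a\in A(s)}[M,L_a].
$$
We take the components of degree $s$. The first summand contributes $[M_0,L_s]=0$, so that
$$
\gamma_{r+1}(J)_s\subseteq\sum_{a\in A(s)}[M_{s-a},L_a].
$$
Here $L_a\subseteq P$. If $s-a\notin Y$, then $[M_{s-a},L_a]\subseteq P$. If $s-a\in Y$, then by induction
$$
[M_{s-a},L_a]\subseteq[P+C_{r-1}(s-a),\,L_a]\subseteq P+C_r(s),
$$
because appending $s$ to an admissible sequence that ends with $s-a$ gives an admissible sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-gr}]
The subgroup of $\Gamma$ generated by $X$ is the direct product of a finite cyclic group and a free abelian group of finite rank, so it embeds in $\T$. As in \cite{sha93}, we can therefore assume that $\Gamma=\T$. Put
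$$
\ell=\lceil\log d\rceil,\qquad m=\lfloor\log d\rfloor,\qquad \delta_i=2^{m-i}/d\quad(0\leqslant i\leqslant m).
$$
Then $\delta_0>1/2$ and $\delta_m=1/d$. Define integers $k_i$ and $e_i$ by
$$
k_0=0,\qquad e_i=d+\ell k_i,\qquad k_{i+1}=de_i .
$$
We prove two statements together, one about subrings and one about modules. It is important that they concern all Lie rings with support in $X$, since they will be applied to subrings.

\begin{proposition}\label{p-main}
Let $0\leqslant i\leqslant m$. The following hold for every $\T$-graded Lie ring $L$ with $\supp L\subseteq X$.
\begin{itemize}
\item[\rm (a)] $L^{(k_i)}\subseteq L\gen{I_{\delta_i}}$.
\item[\rm (b)] If $V$ is a graded $L$-module with $\supp V\subseteq X$ that has a gap of length $\delta_i$, then $VL^{2^{e_i}-1}=0$.
\end{itemize}
\end{proposition}

\begin{proof}
Note that $L_0=0$, since $0\notin X$. Part (a) holds for $i=0$ because $I_{\delta_0}=\T$. We show that (a) for $i$ implies (b) for $i$, and that (b) for $i<m$ implies (a) for $i+1$.

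Assume (a) for $i$, let $V$ be as in (b), and put $Q=L\gen{I_{\delta_i}}$. By Lemmas~\ref{l-kk} and~\ref{l-gap}(b),
$$
VL^{(2^d-1)d^{k_i}}\subseteq V\big(L^{(k_i)}\big)^{2^d-1}\subseteq VQ^{2^d-1}=0 .
$$
Since $(2^d-1)d^{k_i}<2^{d+\ell k_i}=2^{e_i}$, this proves (b) for $i$.

Now assume (b) for some $i<m$, and fix $L$. We prove by induction on $j$ that
\begin{equation}\label{e-ind}
L^{(je_i)}\subseteq L\gen A\quad\text{whenever}\quad I_{\delta_{i+1}}\subseteq A\subseteq\T\ \text{ and }\ |(\supp L)\setminus A|\leqslant j .
\end{equation}
If $j=0$, then $L\gen A=L$. Let $j\geqslant1$, and put
$$
P=L\gen A,\qquad J=L^{((j-1)e_i)},\qquad r=2^{e_i}-1 .
$$
By induction, $J\subseteq L\gen{A\cup\{s\}}$ for every $s\in(\supp L)\setminus A$. Lemma~\ref{l-key} with $A(s)=A$ gives
$$
L^{(je_i)}=J^{(e_i)}\subseteq\gamma_{r+1}(J)\subseteq P+LP^r .
$$
The Lie ring $P$ and its module $L/P$ have supports in $X$. The module has no non-zero components with degrees in $I_{\delta_{i+1}}$, so it has a gap of length $2\delta_{i+1}=\delta_i$. Part (b) applied to $P$ and $L/P$ gives $LP^r\subseteq P$, and \eqref{e-ind} follows.

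Taking $A=I_{\delta_{i+1}}$ and $j=d$ in \eqref{e-ind} we obtain (a) for $i+1$.
\end{proof}

We return to the theorem and assume that $L\neq 0$. The points of $\supp L$ divide the circle into at most $d$ open arcs. Hence $L$, as a module over itself, has a gap of length $1/d=\delta_m$. By Proposition~\ref{p-main}(b) we have $\gamma_{2^{e_m}}(L)=0$. Finally, $e_0=d$ and $e_{i+1}=d+d\ell e_i$, where $d\ell\geqslant2$, so that
$$
e_m=d\big(1+d\ell+\dots+(d\ell)^m\big)\leqslant 2d(d\ell)^m=f(d).
$$
Thus $L^{(f(d))}\subseteq\gamma_{2^{f(d)}}(L)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-p}]
By Lemma~\ref{l-aut}, a Lie ring with a fixed-point-free automorphism of order $p$ embeds in a $(\Z/p\Z)$-graded Lie ring with trivial zero component. The set of non-zero residues is arithmetically free, so Theorem~\ref{t-gr} applies with $d=p$.

Now let $G\ne1$ be a finite group with a fixed-point-free automorphism $\varphi$ of order $p$. It is nilpotent by Thompson's theorem \cite{tho59}. The number of fixed points of an automorphism of a finite group does not increase on passing to a quotient by an invariant normal subgroup; see \cite[Lemma~2.1(b)]{khu25}. Hence $\varphi$ is fixed-point-free on the associated Lie ring $\bigoplus_i\gamma_i(G)/\gamma_{i+1}(G)$, which has the same class as $G$. By the first paragraph, $G^{(f(p))}\leqslant\gamma_{2^{f(p)}}(G)=1$.
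\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-n}]
By Lemma~\ref{l-aut} it suffices to show that every $(\Z/n\Z)$-graded Lie ring $L$ with $L_0=0$ has derived length less than $2^{b-1}n(b+1)^{n/b}$. For the rest of the proof $L$ denotes such a ring, and integers used as degrees are read modulo $n$. For $1\leqslant j\leqslant b$ put
$$
N_j=\{a\in\Z\mid -j<a<0\},\qquad\text{and let}\qquad B=\{1,2,\dots,n-b\}.
$$
Every non-zero residue has exactly one representative in $N_b\cup B$.

We first discard all components with degrees in $B$. The subring $P$ in Lemma~\ref{l-key} need not act nilpotently on $L/P$ now. Instead, we choose the sets $A(s)$ so that admissible sequences cannot go round the circle.

\begin{lemma}\label{l-count}
There is an integer $D_b<n(b+1)^{n/b}$, depending only on $n$ and $b$, such that $L^{(D_b)}\subseteq L\gen{N_b}$.
\end{lemma}

\begin{proof}
Divide $B$, from left to right, into $q=\lceil(n-b)/b\rceil\leqslant n/b$ intervals $B_1,\dots,B_q$ of at most $b$ consecutive integers. For $S\subseteq B$ put
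$$
w(S)=\sum_{i=1}^q|B_i\setminus S|\,(b+1)^{q-i}.
$$
Thus the numbers $|B_i\setminus S|$ are the digits of $w(S)$ in base $b+1$, and $w(S)<(b+1)^q$. We prove by induction on $w(S)$ that
\begin{equation}\label{e-count}
L^{(nw(S))}\subseteq L\gen{N_b\cup S}.
\end{equation}
The lemma is the case $S=\varnothing$. If $w(S)=0$, then $S=B$ and the right-hand side is $L$.

Let $w(S)>0$, and put $A=N_b\cup S$, $P=L\gen A$, and $J=L^{(nw(S)-n)}$. For $s\in B\setminus S$ define
$$
S(s)=\{a\in S\mid a<s+b\},\qquad A(s)=N_b\cup S(s).
$$
If $s\in B_i$, then all elements of $B_1\cup\dots\cup B_i$ are less than $s+b$. So replacing $S$ with $S(s)\cup\{s\}$ preserves the first $i-1$ digits and decreases the $i$th digit. Hence $w(S(s)\cup\{s\})<w(S)$, and $J\subseteq L\gen{A(s)\cup\{s\}}$ by induction. Thus Lemma~\ref{l-key} applies.

Let $r=2^n-1$, and consider an admissible sequence, represented by integers $s_0,\dots,s_r\in B\setminus S$. For each $j\geqslant1$ there is an integer $a$ such that
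$$
s_{j-1}\equiv s_j-a\pmod n,\qquad -b<a<s_j+b .
$$
Then $-b<s_j-a<s_j+b\leqslant n$. Since $s_{j-1}-n\leqslant-b$ and $s_{j-1}+n>n$, the congruence is an equality of integers. Therefore $s_j-s_{j-1}=a>-b$.

Regard $L$ as $\T$-graded by dividing all degrees by $n$. The $P$-module $L/P$ satisfies \eqref{e-gap} with $u=0$ and $\delta=b/n$, and its support has at most $n$ elements. Each $L_{s_j-s_{j-1}}$ lies in $P$. Lemma~\ref{l-gap}(a), applied to $P$, $L/P$, and the numbers $x_j=s_j/n$, shows that
$$
[L_{s_0},L_{s_1-s_0},\dots,L_{s_r-s_{r-1}}]\subseteq P .
$$
By \eqref{e-key} we obtain $L^{(nw(S))}=J^{(n)}\subseteq\gamma_{r+1}(J)\subseteq P$, which is \eqref{e-count}.
\end{proof}

The remaining $b-1$ components are discarded by Kreknin's original argument \cite{kr}. Let $1\leqslant j<b$, and suppose that $L^{(D_{j+1})}\subseteq L\gen{N_{j+1}}$ for all rings $L$ under consideration. Put $K=L\gen{N_{j+1}}$ and $M=[K,K]$. By Lemma~\ref{l-gen},
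$$
M_{-j}=\sum_{a=1}^{j}[K_{a-j},L_{-a}]\subseteq L\gen{N_j},
$$
since the term with $a=j$ is zero, while $a-j$ and $-a$ belong to $N_j$ for $a<j$. Hence $M\gen{N_{j+1}}\subseteq L\gen{N_j}$. Using the supposition first for $L$ and then for $M$, we get
$$
L^{(2D_{j+1}+1)}\subseteq M^{(D_{j+1})}\subseteq M\gen{N_{j+1}}\subseteq L\gen{N_j}.
$$
So we can take $D_j=2D_{j+1}+1$. Since $N_1=\varnothing$, we arrive at $L^{(D_1)}=0$, where
$$
D_1+1=2^{b-1}(D_b+1)=2^{b-1}\big(nw(\varnothing)+1\big)\leqslant 2^{b-1}n(b+1)^{n/b}.
$$
This proves the first assertion of the theorem. For the second, take $b=\lceil\sqrt{(n\log n)/2}\,\rceil$. Then both $b$ and $(n/b)\log(b+1)$ are $(1+o(1))\sqrt{(n\log n)/2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p-low}]
We use triangular derivations in anticommuting variables. As in a Grassmann envelope, extra variables serve to produce an ordinary Lie algebra.

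Put $c=3^{k-1}$ and choose a prime $q>c$ with $q\equiv1\pmod n$. Let $E$ be the exterior algebra over $\mathbb F_q$ on generators $\theta_1,\dots,\theta_k,\varepsilon_1,\dots,\varepsilon_c$. An odd element $u\in E$ anticommutes with the generators, so there is a derivation $u\partial_j$ of $E$ that maps $\theta_j$ to $u$ and the other generators to $0$. Let $L$ be the span of the derivations
\begin{equation}\label{e-basis}
\mu\theta_S\partial_j\qquad\big(1\leqslant j\leqslant k,\quad S\subseteq\{1,\dots,j-1\}\big),
\end{equation}
where $\theta_S$ is the product of the $\theta_i$ with $i\in S$, and $\mu$ is a monomial of positive degree in the $\varepsilon_i$ such that $\deg\mu+|S|$ is odd. For two such derivations $u\partial_i$ and $v\partial_j$ with $i\leqslant j$ we have
$$
[u\partial_i,v\partial_j]=\big((u\partial_i)(v)\big)\partial_j,
$$
because $u$ does not involve $\theta_j$. Hence $L$ is a Lie algebra. The degrees in the $\varepsilon_i$ add under commutation, so $L$ is nilpotent of class at most $c$.

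Give $\theta_i$ weight $k+1-i$, and each $\varepsilon_i$ weight $0$. This defines a $\Z$-grading of $L$ in which the element \eqref{e-basis} has weight
$$
\sum_{i\in S}(k+1-i)-(k+1-j).
$$
This number is negative if $S=\varnothing$ and positive otherwise, and its absolute value is at most $k(k+1)/2<n$. Let $\omega\in\mathbb F_q$ have multiplicative order $n$. Multiplying the component of weight $a$ by $\omega^a$ defines a fixed-point-free automorphism of $L$. Its order is $n$, since $\varepsilon_1\partial_k$ has weight $-1$.

We claim that for $0\leqslant t<k$ the ideal $L^{(t)}$ contains every element \eqref{e-basis} with $j>t$, $S\subseteq\{t+1,\dots,j-1\}$, and $\deg\mu\geqslant3^t$. This is clear for $t=0$. For $t>0$ write $\mu=\mu'\mu''$ with $\deg\mu'=3^{t-1}$. Then
$$
\mu\theta_S\partial_j=[\,\mu'\partial_t,\ \theta_t\mu''\theta_S\partial_j\,],
$$
and both entries lie in $L^{(t-1)}$ by induction. In particular, $0\ne\varepsilon_1\cdots\varepsilon_c\partial_k\in L^{(k-1)}$.

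Since the class of $L$ is less than $q$, the Lazard correspondence turns $L$ into a finite $q$-group with the same derived length and the same automorphisms; see \cite[Chapter~10]{khu98}.
\end{proof}

\begin{remark}
Our improvements are asymptotic, and for small orders the classical estimates are better. We have not decided whether the derived length is bounded by a polynomial in the order of the automorphism, even when the order is prime. In the proof of Theorem~\ref{t-gr}, each of the $\lfloor\log d\rfloor$ halvings of the gap multiplies the bound by about $d\log d$; a polynomial bound would follow if this factor could be made an absolute constant. For composite orders, the only step of that proof that fails is Lemma~\ref{l-kk}. It would be interesting to know whether a quasipolynomial bound holds in Theorem~\ref{t-n} as well.
\end{remark}

\end{document}
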